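\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Level-raising at several primes]{Level-raising of even Galois representations at several primes and the distribution of deformation rings}
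\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, unconditionally and for every $r$, the distribution of the Selmer rank of Ramakrishna's even Galois representation after $r$ primes are added to its level. The case $r=1$ is his conjectured density $2/3$. As $r\to\infty$ we find the distribution of the whole deformation ring, and we deduce that almost every set of $r$ eligible primes raises the level over $\overline{\Z}_3$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $S$ be a finite set of places of $\Q$ containing $3$ and $\infty$, let $G_S$ be the largest quotient of $G_\Q$ unramified outside $S$, and let
\[
\rho:G_S\to\SL_2(\Z_3)
\]
be a continuous surjection with reduction $\overline\rho$. Since $\rho$ is even, Ribet's level-raising theorem for modular forms \cite{Ribet} does not apply to it. We assume throughout that $\rho$ is \emph{rigid}: at each $v\in S$ it lies in a formally smooth local deformation condition $\CC_v$, and the resulting Selmer and dual Selmer groups of $\Ad:=\Ad^0(\overline\rho)$ vanish. Ramakrishna \cite{even1} constructed such a $\rho$ with $S=\{3,349,\infty\}$; see also \cite[Section 11]{FU}, and \cite{Utt} for further examples.

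In \cite{even2}, Ramakrishna allowed new ramification at a prime of
\[
\CC:=\{p\notin S:\ p\equiv1\bmod 3,\ \overline\rho(\operatorname{Frob}_p)\text{ has order }3\},
\]
requiring a Frobenius lift $\sigma_p$ and a generator $\tau_p$ of tame inertia to act, in some basis, by
\begin{equation}\label{shape}
\sigma_p\mapsto\begin{pmatrix}p^{1/2}&1\\0&p^{-1/2}\end{pmatrix},\qquad
\tau_p\mapsto\begin{pmatrix}1&y\\0&1\end{pmatrix}.
\end{equation}
For finite $Q\subset\CC$, let $R_Q$ be the universal ring for deformations of $\overline\rho$ of determinant one that are unramified outside $S\cup Q$, lie in $\CC_v$ for $v\in S$, and have the shape \eqref{shape} at each $p\in Q$. Its tangent space is a Selmer group, which we call $\Sel_Q$. For $\OO=\Z_3$ or $\overline\Z_3$, we say that $Q$ \emph{raises the level over $\OO$} if some $\OO$-valued point of $R_Q$ is ramified at every prime of $Q$.

Ramakrishna's criterion for raising the level at $p$ is $\Sel_{\{p\}}=0$. He predicted that it holds for two thirds of the primes of $\CC$, and Uttenthal \cite{Utt} gathered extensive data in support of this. Fischer and Uttenthal \cite{FU} proved the prediction for $S=\{3,349,\infty\}$, assuming a conjecture $C_{12}$ on character sums of length $q^{1/12}$ to the modulus $q$. Our first result needs no such hypothesis and allows any number of primes.

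Write $\CC(X)=\CC\cap[1,X]$. The \emph{density} of a family of $r$-element sets is the limit, as $X\to\infty$, of its proportion among the $r$-element subsets of $\CC(X)$. Put $\eta_j=\prod_{i=1}^j(1-3^{-i})$, so that $\eta_1=2/3$ and $\eta_\infty=0.56012\ldots$

\begin{theorem}\label{thm:fixed}
Let $r\geq1$ and $0\le c\le r$. The $r$-element sets $Q\subset\CC$ with $\dim\Sel_Q=c$ have density
\[
3^{-c^2}\frac{\eta_r^2}{\eta_c^2\,\eta_{r-c}}.
\]
For a family of $Q$ of density $\eta_r$, we have $R_Q=\Z_3$, and the corresponding representation is onto $\SL_2(\Z_3)$ and ramified at every prime of $Q$.
\end{theorem}

\noindent
When $\Sel_Q\neq0$, the Selmer group does not tell us whether $R_Q$ has a point of characteristic zero. In Ribet's theorem, on the other hand, every eligible prime raises the level once the coefficients are allowed to grow. Our main result is a statistical form of that statement for even representations.

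\begin{theorem}\label{thm:main}
As $r\to\infty$, the following hold for the $r$-element sets $Q\subset\CC$.
\begin{enumerate}
\item The lower density of the $Q$ which raise the level over $\overline\Z_3$, and for which $R_Q$ is a finite flat complete intersection over $\Z_3$, tends to $1$.
\item The upper and lower densities of the $Q$ which raise the level over $\Z_3$ tend to a constant $\kappa$. It is independent of $\rho$, and $0.626<\kappa<0.634$.
\end{enumerate}
\end{theorem}

\noindent
Since $\kappa>\eta_\infty$, for large $r$ a positive proportion of sets raise the level over $\Z_3$ although $\Sel_Q\ne0$. For this reason we distinguish level-raising from Ramakrishna's criterion; the proof in \cite{FU} counts the primes that satisfy the criterion. We do not determine the exact density of all level-raising sets for a fixed $r$. For $r=1$ and coefficients in $\Z_3$, we show that the lower and upper densities lie in $[2/3,7/9]$.

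Theorem \ref{thm:main} comes from a limit law for the rings themselves. Choose $c\ge0$ with probability $3^{-c^2}\eta_\infty/\eta_c^2$. Then choose $g_1,\dots,g_c$ independently from the ideal $(3)+(t_1,\dots,t_c)^2$ of $\Z_3[[t_1,\dots,t_c]]$ according to Haar measure, and put
\[
\mathcal R:=\Z_3[[t_1,\dots,t_c]]/(g_1,\dots,g_c).
\]
The constant $\kappa$ is the probability that $\mathcal R$ has a $\Z_3$-point.

\begin{theorem}\label{thm:law}
Fix $n\geq1$ and a finite local ring $A$. As $r\to\infty$, the upper and lower densities of the $r$-element sets $Q$ with $R_Q/\mm^n\cong A$ both tend to the probability that $\mathcal R/\mm^n\cong A$.
\end{theorem}

\noindent
The proofs go as follows. We attach a power series $f_p$ to each prime $p$ in such a way that every $R_Q$ is cut out by the $f_p$ with $p\in Q$. The variables measure ramification and the relations are traces of Frobenius, much as in the work of Khare and Ramakrishna \cite{KR}. The linear terms form an analogue of the R\'edei matrices studied by Gerth \cite{Gerth}. Its diagonal entries are governed by the cubic spin symbol found in \cite{FU}, a variant of the spin of Friedlander, Iwaniec, Mazur and Rubin \cite{FIMR}.

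We treat the spin with the sieve of \cite{FIMR}. In the sums of type I, \cite{FIMR} and \cite{FU} move an algebraic integer $\alpha$ in the fixed direction $1$. We move it in a direction that is parallel to $\alpha$ modulo a large auxiliary prime. This shrinks the conductor of the resulting character, and after averaging over the auxiliary prime the method of Burgess \cite{Burgess} suffices. In effect we use that method on lattices of rank two; compare \cite{AS}.

We cannot control all the higher coefficients of the $f_p$. We show that those involving distinct primes behave randomly, using a Chebotarev theorem of Lemke Oliver and Smith \cite{LOS}, and that for large $r$ they alone force the law of $R_Q$. The idea of reaching higher invariants by differencing over product sets of primes is due to Smith \cite{Smith}.

\section{Notation}
The maximal ideal of a local ring is $\mm$, the absolute norm is $N$, and $\eps>0$ is arbitrarily small. Implied constants may depend on $\rho$ and $\eps$.

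Let $\zeta$ be a primitive cube root of unity and $k=\Q(\zeta)$. For an algebraic number $x$, let $\|x\|$ be the largest of the numbers $|x'|^2$, where $x'$ runs over its conjugates. Thus $\|x\|=Nx$ on $k$. A fixed extension of $k$ of degree $n$ has $\asymp L^n$ integers with $\|x\|\le L$, and each of its non-zero elements has a unit multiple with $\|x\|^n\ll Nx$.

Let $K$ be the $A_4$-extension cut out by $\Ad$, and let $F\subset K$ be the quartic field fixed by the upper triangular matrices. Put $K'=Kk$ and $F'=Fk$. Then $\Gal(K'/\Q)=A_4\times\Z/2\Z$, and we write $x\mapsto\overline x$ for the generator of the second factor. Let $\sigma\in A_4$ be the image of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, and let $E\subset K'$ be its fixed field, so that $[E:k]=6$. The extension $F'/k$ has no proper intermediate field, and $E\cap F'=k$. Fix a non-zero $w_0\in\OO_{K'}$ with $\sigma w_0=-w_0$.

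Fix a finite set of places $\Sigma\supset S\cup\{2\}$ such that $w_0$ is a $\Sigma$-unit and the ring $\OO'$ of $\Sigma$-integers of $F'$ is principal. Put $U=\OO'^\times$, and remove the primes of $\Sigma$ from $\CC$. The \emph{type} of $\alpha\in F'^\times$ is its image in the finite group $\prod_{v\mid\Sigma}F_v'^\times/F_v'^{\times6}$. Class field theory gives the following fact.
\begin{itemize}
\item[$(*)$] If a character of $G_{F'}$ has order dividing $6$ and is unramified outside $\Sigma$, then its value at the Frobenius of a prime $\alpha\OO'$ depends only on the type of $\alpha$.
\end{itemize}

For non-zero $\Sigma$-integers $x,y$ of $K'$, let $\leg xy$ be the cubic residue symbol of $K'$ with the primes above $\Sigma$ omitted. It vanishes unless $x$ and $y$ are coprime outside $\Sigma$. Cubic reciprocity \cite[Ch.~VI, \S8]{Neukirch} says that
\begin{equation}\label{recip}
\leg xy=\mu\leg yx,
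\end{equation}
where the root of unity $\mu$ depends only on $x$ and $y$ modulo cubes in the completions above $\Sigma$. Symbols of other fields carry a subscript. If $k\subset K_0\subset K'$ and $\mathfrak a$ is an ideal of $K_0$ prime to $\Sigma$, then $\leg x{\mathfrak a}=\leg{N_{K'/K_0}x}{\mathfrak a}_{K_0}$; see \cite[Lemma 3.2]{FU}.

\section{The deformation rings}
Let $\mathcal N_v$ be the tangent space of $\CC_v$. By rigidity and the Poitou--Tate sequence, for any finite set of primes $Q$ disjoint from $S$ the map
\begin{equation}\label{PT}
H^1(G_{S\cup Q},\Ad)\to\bigoplus_{v\in S}\frac{H^1(G_v,\Ad)}{\mathcal N_v}\oplus\bigoplus_{q\in Q}\frac{H^1(G_q,\Ad)}{H^1_{\mathrm{unr}}(G_q,\Ad)}
\end{equation}
is an isomorphism, and every locally trivial class in $H^2(G_{S\cup Q},\Ad)$ is zero. For $q\in\CC$ the summand at $q$ is isomorphic to $H^0(G_q,\Ad)$, which is a line.

Let $p\in\CC$ and $\lambda=p^{1/2}\in1+3\Z_3$. Any lift $\varrho:G_p\to\SL_2(A)$ of $\overline\rho|_{G_p}$ is tame. Put $x=\tr\varrho(\sigma_p)-\lambda-\lambda^{-1}$, and choose a generator $v$ of $A^2$ over $A[\varrho(\sigma_p)]$. In the basis $(\varrho(\sigma_p)-\lambda^{-1})v,\ v$, the first of the equations
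\begin{equation}\label{normal}
\varrho(\sigma_p)=\begin{pmatrix}\lambda+x&1\\x/\lambda&1/\lambda\end{pmatrix},\qquad
\varrho(\tau_p)=\begin{pmatrix}1&y\\0&1\end{pmatrix}
\end{equation}
holds. We call $\varrho$ \emph{unipotent} if the second holds for some $y$. For these matrices, the relation $\sigma_p\tau_p=\tau_p^p\sigma_p$ is equivalent to $xy=0$.

Changing $v$ conjugates by an element of $A[\varrho(\sigma_p)]^\times$. Such an element is upper triangular modulo $x$, so it only multiplies $y$ by a unit. Hence being unipotent is a local deformation condition. Inside it, $y=0$ defines the unramified lifts and $x=0$ defines \eqref{shape}. Its tangent space contains all unramified classes and a ramified one, so it is the whole of $H^1(G_p,\Ad)$.

Define $\widetilde R_Q$ in the same way as $R_Q$, but with the unipotent condition at the primes of $Q$. Put $\PP=\CC(X)$, and fix elements $x_p,y_p\in\widetilde R_\PP$ as above for $p\in\PP$. Let $P_Q=\Z_3[[Y_q:q\in Q]]$. For $f\in P_\PP$, let $f|_Q\in P_Q$ be obtained by setting $Y_q=0$ for $q\notin Q$.

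\begin{proposition}\label{presentation}
The map $P_\PP\to\widetilde R_\PP$, $Y_p\mapsto y_p$, is onto. If $f_p$ is any preimage of $x_p$, its kernel is $(Y_pf_p:p\in\PP)$. Consequently
\[
R_Q=P_Q/(f_p|_Q:p\in Q)\qquad\text{for all }Q\subset\PP.
\]
\end{proposition}

\begin{proof}
By \eqref{PT}, the $y_p$ form a basis of $\mm/(3,\mm^2)$. So the map is onto, and its kernel $I$ lies in $(3,\mm^2)$. Put $I'=\mm I+(Y_pf_p:p\in\PP)\subset I$ and $B=P_\PP/I'$.

The universal representation lifts to $B$ locally: at $v\in S$ by smoothness, and at $p\in\PP$ by \eqref{normal} with $(x,y)=(f_p,Y_p)$. The global obstruction is thus locally trivial, so a global lift exists. By \eqref{PT} we can adjust it to lie in $\CC_v$ for all $v\in S$. It is unipotent at each $p\in\PP$, because one local lift is and the tangent space of that condition is all of $H^1(G_p,\Ad)$.

We obtain a section of $B\to\widetilde R_\PP$. It is onto, since $I\subset(3,\mm^2)$. Hence $I=I'$, and Nakayama's lemma gives the generators of $I$. Finally, $R_Q$ is the quotient of $\widetilde R_\PP$ by the $x_p$ with $p\in Q$ and the $y_p$ with $p\notin Q$.
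\end{proof}

In particular $R_\emptyset=\Z_3$, with universal representation $\rho$. Define $b_p,J_{pq}\in\F_3$ by
\[
f_p\equiv3b_p+\sum_qJ_{pq}Y_q\pmod{\mm^2}.
\]
Let $(\xi_q)$ be the basis of the tangent space of $\widetilde R_\PP$ dual to $(y_q)$. Then
\begin{equation}\label{bJ}
3b_p\equiv\tr\rho(\sigma_p)-2\pmod 9,\qquad J_{pq}=\tr\big(\xi_q(\sigma_p)\overline\rho(\sigma_p)\big),
\end{equation}
and $\Sel_Q$ is the kernel of the matrix $(J_{pq})_{p,q\in Q}$.

The next lemma uses an argument of Boston \cite{Boston}. Write $\Gamma(A)$ for the kernel of $\SL_2(A)\to\SL_2(\F_3)$.

\begin{lemma}\label{image}
Let $A$ be a non-zero finite quotient of $\widetilde R_Q$. The representation $G_\Q\to\SL_2(A)$ is onto, and the image of the commutator subgroup of $G_\Q$ contains $\Gamma(A)$.
\end{lemma}

\begin{proof}
The congruence filtration of $\Gamma(A)$ has graded pieces $\Ad\otimes\mm^i/\mm^{i+1}$. As $\Ad$ is absolutely irreducible, the image meets the first piece in $\Ad\otimes V$ for a subspace $V\subset\mm/\mm^2$. Suppose $V$ is proper. Then $A$ has a quotient $A'$ of order $9$ over which the image meets $\Gamma(A')$ trivially. The representation over $A'$ is therefore unramified at $Q$, so it is $\rho\bmod9$. This contradicts the surjectivity of $\rho$.

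Thus the first piece is filled. Since $[\Ad,\Ad]=\Ad$, commutators fill the others. The last assertion holds because no graded piece has a trivial composition factor.
\end{proof}

\section{The spin symbol}
For non-zero $\alpha,\beta\in\OO'$, put $\beta^*=N_{K'/F'}(\sigma\beta)=N_{F'/k}(\beta)/\beta$ and
\[
[\beta,\alpha]:=\leg{\sigma\beta}{\alpha}=\leg{\beta^*}{\alpha\OO'}_{F'},\qquad s(\alpha):=[\alpha,\alpha].
\]
We call $s$ the \emph{spin}. It is unchanged when $\alpha$ is multiplied by an element of $U^6$. Applying the involutions $x\mapsto\sigma x$ and $x\mapsto\sigma\overline x$, and then \eqref{recip}, we find that
\begin{equation}\label{sym}
[\alpha,\beta]=\mu\,[\beta,\alpha],\qquad[\overline\alpha,\beta]=\mu'\,\overline{[\overline\beta,\alpha]},
\end{equation}
where $\mu$ and $\mu'$ depend only on the types of $\alpha$ and $\beta$.

Each $p\in\CC$ has exactly two prime factors of degree one in $F'$. Choose one of them, $\pp=\alpha_p\OO'$, and take $G_p\subset G_{F'}$ to be a decomposition group at $\pp$. With $e=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, we then have $\overline\rho(\sigma_p)=1+t_pe$ for a sign $t_p$.

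\begin{proposition}\label{entries}
The type of a generator of a prime of degree one determines whether that prime lies above $\CC$. The type of $\alpha_p$ determines $t_p$ and $b_p$. Moreover, there are signs $\epsilon_q$ such that
\[
\zeta^{t_p\epsilon_qJ_{pq}}=\mu\,[\alpha_q,\alpha_p]\,\overline{[\overline\alpha_q,\alpha_p]}
\]
for all $p,q\in\PP$, including $p=q$, where $\mu$ is a root of unity depending only on the types of $\alpha_p$ and $\alpha_q$.
\end{proposition}

\begin{proof}
The group $\overline\rho(G_{F'})$ is cyclic of order $6$, so $(*)$ gives the first assertion and the one about $t_p$. This group fixes $e$. Hence, for every class $\xi\in H^1(G_\Q,\Ad)$, the function $\tr(e\xi)$ is a well-defined homomorphism $G_{F'}\to\F_3$.

As $\Ad$ is a projective $\F_3[\SL_2(\F_3)]$-module, the map $\SL_2(\Z/9\Z)\to\SL_2(\F_3)$ has a section. Let $\rho_0$ be its composite with $\overline\rho$, and write $\rho\equiv(1+3\xi)\rho_0\bmod9$. Then $\tr\rho(\sigma_p)\equiv\tr\rho_0(\sigma_p)+3t_p\tr(e\xi(\sigma_p))$. The assertion about $b_p$ follows from \eqref{bJ} and $(*)$.

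Now put $\beta=\alpha_q$. Let $\chi_\beta\in H^1(G_{F'},\F_3)$ be its Kummer character, normalized by $\zeta$, and let $\xi_\beta\in H^1(G_\Q,\Ad)$ be the corestriction of $\chi_\beta e$. This class is unramified outside $\Sigma\cup\{q\}$. It is ramified at $q$, because exactly one of the eight conjugates of $\beta$ has non-zero valuation at a given place above $q$, and that valuation is one.

The restrictions of $\xi_\beta$ to the places of $\Sigma$ depend only on the type of $\beta$. By \eqref{PT} there is $\xi'\in H^1(G_\Sigma,\Ad)$, depending only on this type, such that $\xi_\beta-\xi'$ lies in $\mathcal N_v$ for $v\in S$ and is unramified on $\Sigma\setminus S$. Thus $\xi_q=\pm(\xi_\beta-\xi')$. By \eqref{bJ} we have $J_{pq}=t_p\tr(e\xi_q(\sigma_p))$, and by $(*)$ the contribution of $\xi'$ depends only on the two types.

We compute $\tr(e\xi_\beta)$ by the double coset formula. The four double cosets of $G_{F'}$ in $G_\Q$ are represented by $1$, $\sigma$ and their products with $x\mapsto\overline x$. The last map fixes $e$ and sends $\chi_\beta$ to $-\chi_{\overline\beta}$. Since $\tr(e^2)=0$ and $\tr(e\cdot\sigma e)=-1$, we obtain
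\[
\tr(e\xi_\beta)=-\operatorname{Cor}_{K'/F'}(\chi_{\sigma\beta}-\chi_{\sigma\overline\beta})=-\chi_{\beta^*}+\chi_{\overline\beta^*}.
\]
Both $\beta^*$ and $\overline\beta^*$ are units at $\pp$, even when $p=q$, since $\beta\beta^*\overline\beta\,\overline\beta^*=N\beta$. Evaluating at $\sigma_p$ gives the formula.
\end{proof}

The following estimate is proved in Sections \ref{sec:sieve}--\ref{sec:II}.

\begin{theorem}\label{thm:spin}
There is $\delta_0\in(0,1/2)$ such that, for each type $w$,
\[
\sum_\alpha s(\alpha)\ll X^{1-\delta_0}.
\]
Here $\alpha$ runs modulo $U^6$ over the elements of type $w$ that generate a prime of $\OO'$ of norm at most $X$.
\end{theorem}

\begin{corollary}\label{third}
Among the $p\in\PP$ with a given value of $b_p$, the number with $J_{pp}=0$ is one third of the total, up to $O(X^{1-\delta_0})$.
\end{corollary}

\begin{proof}
By \eqref{sym}, the square of the cube root of unity $[\overline\alpha_p,\alpha_p]$ depends only on the type of $\alpha_p$. So $J_{pp}=0$ if and only if $s(\alpha_p)$ takes one particular value determined by the type. This holds for every choice of $\alpha_p$, and each $p$ has $2[U:U^6]$ choices modulo $U^6$. Primes of higher degree contribute $O(X^{1/2})$ in Theorem \ref{thm:spin}, so that theorem shows that the three values of the spin are equally frequent within each type.
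\end{proof}

\section{Vinogradov's sieve}\label{sec:sieve}
We use \cite[Proposition 5.2]{FIMR} in the following form. Let $|a_\nn|\le1$ be indexed by the ideals of $\OO_{F'}$, and let $0<\vartheta,\theta<1$. Suppose that
\[
\sum_{N\nn\le X,\ \mathfrak a\mid\nn}a_\nn\ll X^{1-\vartheta+\eps},\qquad
\sum_{N\mathfrak a\le A}\sum_{N\nn\le B}v_{\mathfrak a}w_\nn a_{\mathfrak a\nn}\ll(A+B)^\theta(AB)^{1-\theta+\eps},
\]
the first uniformly in $\mathfrak a$ and the second uniformly in coefficients of modulus at most one. Then $\sum_{N\nn\le X}a_\nn\Lambda(\nn)\ll X^{1-\vartheta\theta/(2+\theta)+\eps}$.

Let $\mathcal D$ be a fundamental cone for $(\OO_{F'}^\times)^6$ acting on $(F'\otimes\mathbb R)^\times$, and let $\mathcal D(X)=X^{1/8}\mathcal D(1)$ be its part of norm at most $X$. We may take $\mathcal D(1)$ to be bounded, with Lipschitz parametrizable boundary \cite[Ch.~VI, \S3]{Lang}. Put $\nu=10^{-3}$. We shall prove two estimates.

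\begin{proposition}\label{typeI}
Let $L\geq 2$, and let $m\in\OO_k$ satisfy $0<\|m\|\le L^\nu$. Let $\mathcal A\subset\OO_{F'}\setminus\{0\}$ be a union of residue classes modulo $m$ whose elements all have the same type. Then
\[
\sum_{\alpha\in\mathcal A\cap\mathcal D(L^4)}s(\alpha)\ll L^{4-\nu/13}.
\]
\end{proposition}

\begin{proposition}\label{typeII}
Let $i,j\in\{0,1,2\}$ be not both zero, and let $|v_\alpha|,|w_\beta|\le1$. Summing over non-zero $\alpha,\beta\in\OO_{F'}$, and omitting any factor with exponent zero, we have
\[
\sum_{\|\alpha\|^4\le A}\ \sum_{\|\beta\|^4\le B}v_\alpha w_\beta[\beta,\alpha]^i[\overline\beta,\alpha]^j\ll(AB)^{1+\eps}\min(A,B)^{-1/48}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:spin}]
For $\nn$ prime to $\Sigma$, let $a_\nn=[U:U^6]^{-1}\sum s(\alpha)$, summed modulo $U^6$ over the generators of $\nn\OO'$ of type $w$. Put $a_\nn=0$ for other $\nn$.

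The fractional ideals supported above $\Sigma$, modulo those generated by elements of $U^6$, form a finite group. Choose integral representatives $\mathfrak b$ for it. Each class $\alpha U^6$ contains exactly one element of $\mathcal D$ whose $\Sigma$-part is one of the $\mathfrak b$. So the sum of type I splits into boundedly many sums as in Proposition \ref{typeI}, with $L^4=XN\mathfrak b$ and a rational integer $m\ll N\mathfrak a$. We use that proposition if $N\mathfrak a\le X^{\nu/9}$, and the trivial bound $X/N\mathfrak a$ otherwise. This gives $\vartheta=\nu/52$.

Every ideal $\nn\OO'$ has generators $\beta\in\OO_{F'}$ with $\|\beta\|^4\ll N\nn$ in each class modulo $U^6$. By \eqref{sym}, $s(\alpha\beta)=\mu\,s(\alpha)s(\beta)[\beta,\alpha]^2$. After fixing the types of $\alpha$ and $\beta$, Proposition \ref{typeII} gives $\theta=1/48$. The sieve and partial summation complete the proof.
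\end{proof}

\section{Two counting lemmas}
The first lemma is Burgess's moment estimate \cite{Burgess}, over $k$.

\begin{lemma}\label{burgess}
Let $q\in\OO_k$ be squarefree and prime to $3$, with $\|q\|\le H^{100}$, and let $0<\theta\le1$. There are $\ll\|q\|^{1/2+\eps}\theta^{-100}$ classes $t\bmod q$ for which
\[
\bigg|\sum_{u\in\OO_k,\ \|u\|\le H}\leg{t+u}{q}_k\bigg|\ge\theta H.
\]
\end{lemma}

\begin{proof}
Expand the $100$th moment over $t$ as a sum over $u_1,\dots,u_{100}$. The $O(H^{50})$ tuples in which every entry is repeated contribute $\ll\|q\|H^{50}$. If $u_j$ occurs only once, then Weil's bound at each prime factor of $q$ shows that the sum over $t$ is
\[
\ll\|q\|^{1/2+\eps}\prod_{i\ne j}\|\gcd(q,u_i-u_j)\|.
\]
Since $\sum_{0<\|u\|\le4H}\|\gcd(q,u)\|\ll H\|q\|^\eps$, the moment is $\ll\|q\|^{1/2+\eps}H^{100}$.
\end{proof}

\begin{lemma}\label{quadric}
Fix a non-degenerate quadratic form $\Phi$ on the $k$-vector space $E$. For $T\ge2$, $V\geq1$ and a non-zero ideal $\mathfrak g$ of $\OO_E$,
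\[
\#\{z\in\mathfrak g:\ \Phi(z)=0,\ \|z\|\le T,\ 0<Nz\le V\}\ll T^\eps(V/N\mathfrak g)^{2/3}.
\]
\end{lemma}

\begin{proof}
We may assume $N\mathfrak g\le V\le T^6$. Put $B=(V/N\mathfrak g)^{1/6}$. Minkowski's theorem gives a non-zero $\gamma\in\mathfrak g^{-1}$ with $\|\gamma\|^6\ll1/N\mathfrak g$. Write $\gamma z=uz'$, where $u$ is a unit and $z'\in\OO_E$ has $\|z'\|\ll B$. As $\|u\|\le T^{O(1)}$, there are $\ll T^\eps$ possible $u$. For each of them, $z'$ is a zero of a non-degenerate form in six variables over $k$ of height $T^{O(1)}$.

After a linear substitution of bounded height, this form is
\[
\Phi_1(z_1+l_1,z_2+l_2)+\Phi_2(z_3,\dots,z_6),
\]
where $\Phi_1,\Phi_2$ are non-degenerate and $l_1,l_2$ are linear in $z_3,\dots,z_6$. The variables lie in $\OO_k$ and have norm $\ll B$. There are $O(B^3)$ zeros of $\Phi_2$, and each leaves $O(B)$ choices of $(z_1,z_2)$. Each of the other $O(B^4)$ values of $(z_3,\dots,z_6)$ leaves $\ll T^\eps$ choices, by the divisor bound in the quadratic $k$-algebra attached to $\Phi_1$. The total is $\ll T^\eps B^4$.
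\end{proof}

\section{Sums of type I}
We prove Proposition \ref{typeI}. Let $L$ be large, put $\mathcal B=\mathcal A\cap\mathcal D(L^4)$, and set
\[
M=L^{6/5},\qquad D=M^{3/4}=L^{9/10},\qquad T=LD/M=L^{7/10},\qquad H=L^{1/20}.
\]
Let $\varpi$ run over generators of the primes of $k$ with $M<\|\varpi\|\le2M$, one for each prime. We work with pairs $(\varpi,\alpha)$, where $\alpha\in\mathcal B$. A set of pairs is \emph{negligible} if its size is $\ll ML^{4-\nu/12+\eps}$. Note that $ML^4=(LDT)^2$.

\subsection*{The direction}
For each line through the origin in the four-dimensional $\OO_k/\varpi$-space $\OO_{F'}/\varpi$, fix a non-zero $\delta$ in its preimage with $\|\delta\|$ minimal. The preimage has index $\|\varpi\|^3$, so $\|\delta\|\ll D$ by Minkowski's theorem. Every non-zero multiple $x$ of $\varpi$ has $\|x\|>M$. Hence $\varpi\nmid\delta$, and by minimality $\delta$ is a primitive vector of the $\OO_k$-lattice $\OO_{F'}$.

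For the same reason $\varpi$ divides no $\alpha\in\mathcal B$, as $\|\alpha\|\ll L$. Each pair $(\varpi,\alpha)$ therefore determines a line, and so a vector $\delta$. The pairs with $\alpha\in k\delta$ number $\ll M\sum_{\|\delta\|\ll D}L/\|\delta\|\ll MLD^3$. This is negligible, and we discard them.

For the other pairs, consider the plane $\Pi=\OO_{F'}\cap(k\alpha+k\delta)$, and extend $\delta$ to an $\OO_k$-basis $\delta,\beta$ of it. Then $\alpha=a\delta+\varpi n\beta$ with $a,n\in\OO_k$ and $n\ne0$. Put
\[
z=w_0(\beta\,\sigma\delta-\delta\,\sigma\beta)\in\OO_E.
\]
The group $A_4$ is transitive on the six pairs of $k$-embeddings of $F'$. So, up to fixed factors, the six conjugates of $z$ over $k$ are the Pl\"ucker coordinates of $\Pi$. It follows that $z$ is a non-zero point of a fixed non-degenerate quadric, that $z$ determines $\Pi$, and that $\Pi$ has covolume $\asymp\|z\|$. We scale $\beta$ by a unit so that $z$ depends only on $\Pi$. From
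\begin{equation}\label{Delta}
\Delta:=\alpha\,\sigma\delta-\delta\,\sigma\alpha=\varpi nz/w_0
\end{equation}
we get $\|nz\|\ll T$.

By Lemma \ref{quadric}, there are $\ll L^\eps T_1^4$ planes with $\|z\|\le T_1\ll T$. A reduced basis of $\Pi$ has $\|\beta_1\|\|\beta_2\|\asymp\|z\|$, and $T<D<L$. So $\Pi$ contains $\ll L^2/\|z\|$ possible $\alpha$ and $\ll D^2/\|z\|$ possible $\delta$. These determine $\varpi$, since $\|\varpi n\|\ll LD$ is smaller than $M^2$.

\subsection*{The conductor}
For each plane write $N_{E/k}z=qg$, where $q$ is the product of the primes of $k$ outside $\Sigma$ that divide $N_{E/k}z$ exactly once. Let $(z)=\mathfrak q\mathfrak g$ be the corresponding factorization in $E$.

Let $\pi\mid q$ be prime, and let $\mathfrak r$ be the prime factor of $\mathfrak q$ above it. Then $\OO_E/\mathfrak r=\OO_k/\pi$, and $1,w_0$ is a local basis of $\OO_{K'}$ over $\OO_E$ at $\mathfrak r$. In this basis the determinant of $\beta,\delta$ is a unit multiple of $z$, which has valuation one at $\mathfrak r$. So the image of $\Pi$ in $\OO_{K'}/\mathfrak r\OO_{K'}$ is a line over $\OO_k/\pi$, say with generator $\omega_\pi$. We obtain a surjective linear map $\psi:\Pi\to\OO_k/q$, which we fix for each plane, with
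\begin{equation}\label{psi}
x\equiv\psi(x)\,\omega_\pi\pmod{\mathfrak r\OO_{K'}}\qquad(x\in\Pi,\ \pi\mid q).
\end{equation}
This plays the part of the field lowering of \cite{KM} and \cite{FU}.

We discard the planes with $Nz\le T^6L^{-\nu}$ or $\|g\|>L^\nu$. Since $g$ is squarefull up to a bounded factor, there are $\ll Z^{1/2+\eps}$ possible $\mathfrak g$ with $Z<N\mathfrak g\le2Z$. By Lemma \ref{quadric}, we have thus discarded $\ll T^4L^{-\nu/6+\eps}$ planes. Those with $\|z\|\asymp T_1$ account for
\[
\ll L^\eps(LD/T_1)^2\min(T_1^4,\,T^4L^{-\nu/6})\le(LDT)^2L^{-\nu/12+\eps}
\]
pairs, which is negligible.

We also discard the pairs with $\|\gcd(q,\psi(\delta))\|>L^\nu$. For $d\mid q$, the condition $d\mid\psi(\delta)$ defines a sublattice of $\Pi$ of index $\|d\|$. It contains $\ll1+D^2/\|dz\|$ primitive vectors with $\|\delta\|\ll D$; the term $1$ covers the case in which all of them are proportional. Summing over $\alpha$, $d$ and $\Pi$ shows that these pairs are negligible too.

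For the pairs that remain, $\|z\|\ge TL^{-\nu/6}$, and so $\|n\|\ll L^{\nu/6}$. Put
\[
h=mng,\qquad q'=q/\gcd(q,h\psi(\delta)),\qquad t=\frac{\psi(\alpha)}{h\psi(\delta)}\bmod q'.
\]
Then $\|h\|\le L^{3\nu}$ and $T^6L^{-6\nu}\le\|q'\|\ll T^6$.

\begin{lemma}\label{line}
For each remaining pair there is $C$ with $|C|\le1$ such that
\[
s(\alpha+uh\delta)=C\leg{t+u}{q'}_k^2\qquad(u\in\OO_k,\ \|u\|\le H).
\]
\end{lemma}

\begin{proof}
Put $\alpha_u=\alpha+uh\delta$. These elements lie in $\mathcal A$, satisfy $\|\alpha_u\|\ll L$, and all give the same $\Delta$ in \eqref{Delta}. Modulo any prime of $K'$ dividing $\Delta$, the vectors $(\alpha_u,\sigma\alpha_u)$ span at most a line. By the Chinese remainder theorem, choose $\gamma\in\OO_{K'}$ such that $(x,y)\mapsto x+\gamma y$ is injective on this span at each such prime outside $\Sigma$. Put
\[
x_u=\alpha_u+\gamma\,\sigma\alpha_u,\qquad x=\delta+\gamma\,\sigma\delta.
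\]
We also take $\gamma$ so small at the finite places above $\Sigma$ that $x\neq0$ and every $x_u/\alpha_u$ is a non-zero cube there. We have $x_u=x_0+uhx$ and $\Delta=x_u\,\sigma\delta-x\,\sigma\alpha_u$.

Suppose that $\alpha_u$ and $\sigma\alpha_u$ are coprime outside $\Sigma$. Then, outside $\Sigma$, $x_u$ is coprime to $\Delta$, and hence to $x$. Repeated use of \eqref{recip} gives
\[
s(\alpha_u)=\leg{\sigma\alpha_u}{x_u}=\leg{\Delta}{x_u}\overline{\leg{x}{x_u}}=\mu\,\overline{\leg{x_0}{x}}\leg{x_u}{\Delta},
\]
with $\mu$ independent of $u$. If they are not coprime, then both ends vanish.

It remains to factor $\leg{x_u}{\Delta}$ according to \eqref{Delta}. The factors at $n$ and $\mathfrak g$ do not depend on $u$, since both divide $h$. Modulo $\varpi$ we have $x_u\equiv(a+uh)x$, and $\varpi\nmid a+uh$ because $\varpi\nmid\alpha_u$. As
\[
\leg{a+uh}{\varpi}=\leg{a+uh}{\varpi}_k^{12}=1,
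\]
the factor at $\varpi$ does not depend on $u$ either. By \eqref{psi}, the factor at $\mathfrak q$ is a constant times $\leg{\psi(\alpha)+uh\psi(\delta)}{q}_k^2$, and the lemma follows.
\end{proof}

\begin{lemma}\label{injective}
At most six of the remaining pairs have given values of $\Pi$, $n$, $q'$ and $t$.
\end{lemma}

\begin{proof}
Let $(\alpha,\delta)$ and $(\alpha',\delta')$ come from two such pairs, and put $y=\alpha\delta'-\alpha'\delta$. By \eqref{psi}, both $y$ and $\sigma y$ lie in $\mathfrak r\OO_{K'}$ for each $\pi\mid q'$. Since $\pi$ is unramified in $K'$, it follows that $q'^2\mid N_{F'/k}y$. But
\[
\|N_{F'/k}y\|\ll(LD)^4=L^{38/5},\qquad\|q'\|^2\ge L^{42/5-12\nu}.
\]
So $y=0$. Multiplication by $\delta'/\delta=\alpha'/\alpha$ therefore preserves the two-dimensional space $k\Pi$. Thus $\delta'/\delta$ has degree at most two over $k$, so it lies in $k$. It is a unit, as both vectors are primitive.
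\end{proof}

\begin{proof}[Proof of Proposition \ref{typeI}]
Let $\mathcal S(\varpi,\alpha)$ be the average of $s(\alpha+uh\delta)$ over $\|u\|\le H$. By Lemmas \ref{burgess}, \ref{line} and \ref{injective}, the number of remaining pairs with $|\mathcal S(\varpi,\alpha)|>L^{-\nu}$ is
\[
\ll L^\eps\cdot T^4\cdot L^{\nu/6}\cdot T^3L^{100\nu}\ll L^{5+\nu}.
\]
The four factors count $q'$, $\Pi$, $n$ and $t$. Since $ML^4=L^{26/5}$, these pairs are negligible.

Now fix $\varpi$. The sets $\mathcal B\cap(\alpha+\OO_k\delta)$ partition $\mathcal B$. Each is either wholly discarded or wholly retained, and $\delta$ and $h$ are constant on a retained one. Translating it by $uh\delta$ changes the sum of $s$ over it by at most twice the number of its points that leave $\mathcal D(L^4)$. As $\|uh\delta\|\ll L^{1-1/25}$ and the boundary is Lipschitz, there are $O(L^{4-1/50})$ such points in all. Averaging over $u$ and summing over $\varpi$, we get
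\[
\frac M{\log M}\bigg|\sum_{\alpha\in\mathcal B}s(\alpha)\bigg|\ll ML^{4-\nu/12+\eps}+ML^{4-\nu}+ML^{4-1/50}.\qedhere
\]
\end{proof}

\section{Sums of type II}\label{sec:II}
We prove Proposition \ref{typeII} by the H\"older argument of \cite[Section 21]{FI}. After splitting into types, \eqref{sym} lets us exchange $\alpha$ and $\beta$, so we assume $A\le B$. Write $\mathcal S$ for the sum and $\phi_\alpha(\beta)=[\beta,\alpha]^i[\overline\beta,\alpha]^j$. This function of $\beta$ is completely multiplicative and periodic modulo $N\alpha$.

We claim that $\phi_\alpha\overline{\phi_{\alpha'}}$ has mean zero if some prime $p\notin\Sigma$ divides $N(\alpha\alpha')$ exactly once. Say $\pp\mid\alpha$ lies above $p$, and let $\pi$ be the prime of $k$ below $\pp$. The factor of $\phi_\alpha\overline{\phi_{\alpha'}}$ at $p$ is $\big(\frac{\beta^*}{\pp}\big)_{F'}^i\big(\frac{\overline\beta^*}{\pp}\big)_{F'}^j$. The two symbols depend on $\beta$ modulo $\pi$ and $\overline\pi\neq\pi$ respectively. Write $\OO_{F'}/\pi=\OO_{F'}/\pp\times C$, where $C$ is an \'etale cubic $\F_p$-algebra. Then $\beta^*\bmod\pp$ is the norm of the image of $\beta$ in $C$. The norm maps $C^\times$ onto $\F_p^\times$, so each symbol has mean zero, as does its square. This proves the claim.

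The claim covers all but $\ll A^{1+\eps}$ pairs $(\alpha,\alpha')$. Put $B_1=B^{24}$. For the pairs that it covers, cutting into boxes of side $N(\alpha\alpha')\le A^2$ shows that the sum of $\phi_\alpha\overline{\phi_{\alpha'}}$ over $\|\beta\|^4\le B_1$ is $\ll A^2B_1^{7/8}$. H\"older's inequality and multiplicativity give
\[
|\mathcal S|^{24}\ll A^{23}B^\eps\sum_{\|\beta\|^4\le B_1}\Big|\sum_\alpha v'_\alpha\phi_\alpha(\beta)\Big|
\]
for some $|v'_\alpha|\le1$. By the Cauchy--Schwarz inequality, this is
\[
\ll A^{23}B^\eps B_1^{1/2}\big(A^{1+\eps}B_1+A^4B_1^{7/8}\big)^{1/2}\ll A^{24-1/2}B^{24+\eps}.
\]
This proves Proposition \ref{typeII}, and with it Theorem \ref{thm:spin}.

\section{The distribution of the relations}
We now make the choices in Proposition \ref{presentation} at random, independently for each $p\in\PP$. First we replace $\tau_p$ by $\tau_p^{-1}$ with probability $1/2$, which changes the signs of $y_p$ and $J_{pp}$. Then we choose $f_p$ among the preimages of $x_p$ according to Haar measure. The rings $R_Q$ do not depend on these choices.

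We need the following consequence of \cite[Definition 1.8 and Theorem 1.9]{LOS}. Fix $d\geq2$ and $0<\eps<1$. There is $c_0>0$ such that all but $O(Z^{2\eps})$ of the non-trivial Galois extensions of $\Q$ of degree at most $d$ and discriminant at most $Z$ satisfy
\begin{equation}\label{cheb}
\bigg|\sum_{p\le X}\chi(\operatorname{Frob}_p)\bigg|\le\frac X{\log X}\exp\big(-c_0\sqrt{\log X}\big)
\end{equation}
for every faithful irreducible character $\chi$ and every $X\ge(\log Z)^{2+d/(2\eps)}$. Ramified primes are omitted from the sum.

\begin{lemma}\label{newprime}
Fix $j\ge0$ and a non-trivial continuous character $\phi$ of the maximal ideal of $\Z_3[[Y_1,\dots,Y_j]]$. For all but $o(|\PP|^j)$ tuples $Q\in\PP^j$,
\[
\sum_{p\in\PP}\mathbb E\,\phi(f_p|_Q)=o(|\PP|)\qquad(X\to\infty).
\]
The expectation is over $f_p$, and the estimate is uniform in $Q$ and in the choice of signs.
\end{lemma}

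\begin{proof}
Choose $n$ with $\phi$ trivial on $\mm^n$, and put $A=\widetilde R_Q/\mm^n$. Modulo $\mm^n$, the series $f_p|_Q$ is uniformly distributed among the preimages of $x_p\in A$. So it suffices to show that $x_p$ equidistributes in the maximal ideal of $A$.

Let $\Omega$ be the field cut out by the representation over $A$ and the $3^n$th roots of unity. By Lemma \ref{image}, $\Gamma(A)$ is a normal subgroup of $\Gal(\Omega/\Q)$ fixing those roots of unity. The coset of $\Gamma(A)$ containing $\sigma_p$ determines whether $p\in\CC$, and if so the image of $p^{1/2}$ in $A$. On a coset of $\Gamma(A)$ above an element of order $3$, the trace is equidistributed in $2+\mm$: one off-diagonal entry is a unit, and the two diagonal entries vary freely. It is therefore enough to show that Frobenius elements equidistribute in $\Gal(\Omega/\Q)$.

Each non-trivial irreducible character of this group is a faithful character for a subfield of bounded degree and discriminant $X^{O(1)}$. Only finitely many such subfields are unramified outside $S$, and the usual Chebotarev theorem applies to them. Taking $\eps$ small, all but $O(X^{1/2})$ of the others satisfy \eqref{cheb}. We exclude the tuples $Q$ containing one of the $O(X^{1/2}\log X)$ primes that ramify in an exceptional field.
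\end{proof}

Fix $r$, and choose $Q=(p_1,\dots,p_r)$ uniformly among the tuples of distinct primes in $\PP$. Write $Y_i=Y_{p_i}$ and $f_i=f_{p_i}|_Q$. Then $\mathbf f=(f_1,\dots,f_r)$ is a random element of the compact space of $r$-tuples in the maximal ideal of $\Z_3[[Y_1,\dots,Y_r]]$. By a \emph{limit law} we mean a weak limit of its distribution along a sequence $X\to\infty$.

Write $\mathbf f\equiv3b+JY\bmod\mm^2$. The \emph{support} of a coefficient of $f_i$ consists of $i$ and the indices of the variables in its monomial. Once the series $f_p$ are fixed, each coefficient is a function of the primes indexed by its support. For non-empty $I$ and $i\notin I$, let $c(i,I)\in\F_3$ be the reduction of the coefficient of $\prod_{j\in I}Y_j$ in $f_i$.

\begin{proposition}\label{limit}
Every limit law has the following properties.
\begin{enumerate}
\item For each $i$, the series $f_i|_{Y_i=0}$ is Haar distributed in the maximal ideal, and it is independent of $(f_j|_{Y_i=0})_{j\ne i}$.
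\item The pair $(b,J)$ is uniformly distributed in $\F_3^r\times\operatorname{Mat}_r(\F_3)$.
\item Each $c(i,I)$ is uniformly distributed, and it is independent of the family of all coefficients whose support does not contain $I\cup\{i\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Lemma \ref{newprime} on fixing the signs, the other primes and their series.

For (2), we show that each non-trivial character $\zeta^{\sum u_ib_i+\sum u_{ij}J_{ij}}$ has mean $o(1)$. Suppose that $u_{ij}\neq0$ for some $i\ne j$. Fix everything except $p_i$ and $p_j$, choose their generators $\alpha,\beta\in\OO_{F'}$ with $\|\alpha\|^4,\|\beta\|^4\ll X$, and split according to the types and signs in Proposition \ref{entries}. By \eqref{sym}, we get bilinear sums with kernel
\[
[\beta,\alpha]^{u+u'}[\overline\beta,\alpha]^{u'-u},\qquad(u,u')=(\pm u_{ij},\pm u_{ji}).
\]
The two exponents are not both zero modulo $3$. By Proposition \ref{typeII}, these sums are $O(X^{2-1/48+\eps})$.

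If all the off-diagonal $u_{ij}$ vanish, we need only the equidistribution of $(b_p,J_{pp})$ in $\F_3^2$. The first entry is equidistributed by Lemma \ref{newprime} with $j=0$. Given its value, the second is equidistributed by Corollary \ref{third} and the random choice of sign.

For (3), put $d=|I|$, and write $c(p;q_1,\dots,q_d)$ for $c(i,I)$ as a function of its primes. Fix all the series $f_p$ and the primes outside $I\cup\{i\}$. A character of finitely many of the other coefficients is then a product of functions of modulus one, each independent of at least one of $p,q_1,\dots,q_d$. Apply the Cauchy--Schwarz inequality $d$ times, doubling each $q_j$ in turn. The $2^d$th power of the modulus of the correlation between $\zeta^{\pm c}$ and this character is at most
\[
\mathop{\mathbb E}_{q_j^0,\,q_j^1}\ \bigg|\frac1{|\PP|}\sum_{p\in\PP}\ \prod_{\omega\in\{0,1\}^d}\zeta^{(-1)^{\omega_1+\dots+\omega_d}c(p;\,q_1^{\omega_1},\dots,q_d^{\omega_d})}\bigg|+o(1).
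\]
When the $2d$ primes $q_j^0,q_j^1$ are distinct, the product is a fixed non-trivial character of the restriction of $f_p$ to their variables. Given the signs, the $f_p$ are independent, so the average over $p$ has variance at most $1/|\PP|$. Its expectation is $o(1)$ for almost all tuples, by Lemma \ref{newprime}. Hence the displayed bound has expectation $o(1)$, which proves (3).
\end{proof}

\section{Level-raising of even Galois representations}
We pass from limit laws to densities as follows. If a property of $Q$ is implied by an open condition on $\mathbf f$, then its lower density is at least the probability of that condition under some limit law. To see this, take a convergent subsequence of a sequence of $X$ realizing the lower density.

We also use two facts about complete Noetherian local rings with residue field $\F_3$. By Nakayama's lemma, finiteness of a quotient by a given number of relations is an open condition on the relations. A non-maximal prime ideal has infinite index, and hence Haar measure zero.

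\begin{lemma}\label{new}
Fix $r$. For a family of $Q$ of density one, every $\overline\Z_3$-point of $R_Q$ is ramified at every prime of $Q$.
\end{lemma}

\begin{proof}
Work with a limit law. For $I\subset\{1,\dots,r\}$, put $R_I=P_I/(f_j|_I:j\in I)$. We show by induction on $|I|$ that, almost surely, $R_I/(f_i|_I)$ is finite for all $i\notin I$.

First, $\dim R_I\le1$. Indeed $R_\emptyset=\Z_3$, and for $j\in I$ the ring $R_I/(Y_j)=R_{I\setminus\{j\}}/(f_j|_{I\setminus\{j\}})$ is finite by induction. By Proposition \ref{limit}(1), $f_i|_I$ almost surely avoids the finitely many non-maximal primes of $R_I$. This completes the induction.

It follows that all the rings $R_Q/(Y_i)$ are finite for a family of density one. A point unramified at $p_i$ would factor through $R_Q/(Y_i)$, which has no point of characteristic zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
We have $\Sel_Q=\ker J$, and $J$ is equidistributed by Proposition \ref{limit}(2). The stated density is the proportion of matrices of corank $c$ in $\operatorname{Mat}_r(\F_3)$. If $J$ is invertible, then $R_Q=\Z_3$ by Proposition \ref{presentation}. Lemmas \ref{image} and \ref{new} give the remaining assertions.
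\end{proof}

\noindent
If $r=1$, $J=0$ and $b\ne0$, then $f_1(y)\equiv3b\bmod9$ for all $y\in3\Z_3$, so $R_Q$ has no $\Z_3$-point. This happens with density $2/9$, which gives the upper bound $7/9$ stated in the introduction.

To treat singular $J$, we eliminate as many variables as possible. For each $J$, of corank $c$ say, fix $A,B\in\operatorname{GL}_r(\Z_3)$ with $AJB=\operatorname{diag}(0_c,1_{r-c})$ over $\F_3$. Write
\[
Y=B(t,v),\qquad A\mathbf f=(G,G'),\qquad Ab=(b',b''),
\]
where $t$, $G$ and $b'$ have $c$ entries. Let $\nn$ be the maximal ideal of $\Z_3[[t]]$. By Hensel's lemma, $G'(t,v)=0$ has a unique solution $v(t)$ with entries in $\nn$, and $v(t)\equiv-3b''\bmod\nn^2$. Put $g(t)=G(t,v(t))$. Then $(c,g)$ depends continuously on $\mathbf f$, and
\[
R_Q\cong\Z_3[[t_1,\dots,t_c]]/(g_1,\dots,g_c),\qquad g\equiv3b'\pmod{\nn^2}.
\]

\begin{proposition}\label{haar}
Choose any limit law for each $r$. As $r\to\infty$, the distribution of $(c,g)$ converges weakly to the one used to define $\mathcal R$.
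\end{proposition}

\begin{proof}
The distribution of $c$ converges to the required one by Theorem \ref{thm:fixed}. Fix $c\geq1$ and $n\geq2$, and condition on $J$ having corank $c$. Let $a_j\in\F_3^c$ consist of the first $c$ entries of the $j$th column of $A\bmod 3$. Let $l_j\in\nn/\nn^2$ be the $j$th entry of $B(t,-3b'')$. Call $(J,b'')$ \emph{rich} if each element of $\F_3^c\times\nn/\nn^2$ occurs at least $n$ times among the $(a_j,l_j)$.

Use the basis $t_1,\dots,t_c,3$ of $\nn/\nn^2$. As $j$ varies, the coordinates of $(a_j,l_j)$ give $2c+1$ vectors in $\F_3^r$. They are a basis of the left kernel of $J$, a basis of $\ker J$, and the vector $-B(0,b'')$. By Proposition \ref{limit}(2), the two kernels are independent uniformly distributed subspaces of dimension $c$, and, given $J$, the last vector is uniformly distributed modulo $\ker J$. Richness depends only on the two kernels and this coset. So, up to $o(1)$, its probability is the same as for $2c+1$ independent uniform vectors. This probability tends to one as $r\to\infty$.

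The vector $b'$ is uniformly distributed and independent of $(J,b'')$. It therefore suffices to fix $(b,J)$ with $(J,b'')$ rich, and to show that $g-3b'$ is uniformly distributed in $(\nn^2/\nn^{n+1})^c$.

Let $2\le d\le n$. Let $g^{<d}$ be the tuple obtained in place of $g$ when the terms of degree at least $d$ in $Y$ are deleted from $\mathbf f$. This deletion does not change $v(t)$ modulo $\nn^d$, and all first derivatives of $G$ lie in the maximal ideal. Hence
\begin{equation}\label{top}
g\equiv g^{<d}+\sum_{i=1}^ra_i\,f_i^{(d)}(l_1,\dots,l_r)\pmod{\nn^{d+1}},
\end{equation}
where $f_i^{(d)}$ is the homogeneous part of degree $d$ of $f_i\bmod3$. We claim that the sum in \eqref{top} is uniformly distributed in $(\nn^d/\nn^{d+1})^c$ and independent of the coefficients of degree less than $d$. Those coefficients determine $g^{<d}$, and so $g\bmod\nn^d$. The proposition thus follows from the claim by induction on $d$.

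Let $\phi$ be a non-zero linear form on $(\nn^d/\nn^{d+1})^c$. It is non-zero on some element $a\,l'_1\cdots l'_d$ with $a\in\F_3^c$ and $l'_1,\dots,l'_d\in\nn/\nn^2$. By richness, we can choose $i$ with $a_i=a$. We can also choose a set $I$ of $d$ indices $j$ with $a_j=0$ for which the $l_j$ are $l'_1,\dots,l'_d$. As $a\neq0$, we have $i\notin I$.

Apply $\phi$ to the sum in \eqref{top}. The coefficient $c(i,I)$ occurs with a non-zero multiplier. Every other coefficient of degree at most $d$ whose support contains $I\cup\{i\}$ has degree exactly $d$ and belongs to some $f_j$ with $j\in I$. It does not occur, since $a_j=0$. By Proposition \ref{limit}(3), the value of $\phi$ is uniformly distributed and independent of the coefficients of lower degree, which include $b$ and $J$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:law} and \ref{thm:main}]
Suppose that a property of $R_Q$ is implied by an open condition on $(c,g)$. By Proposition \ref{haar}, the limit inferior as $r\to\infty$ of its lower density is at least the probability of that condition for $\mathcal R$. The isomorphism class of $R_Q/\mm^n$ is a locally constant function of $(c,g)$, so Theorem \ref{thm:law} follows.

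In the definition of $\mathcal R$, each $g_i$ almost surely avoids the minimal primes of $(3,g_1,\dots,g_{i-1})$. Hence $\mathcal R/3\mathcal R$ is almost surely finite, and this is an open condition. When it holds, $g_1,\dots,g_c,3$ is a regular sequence. The ring is then a non-zero finite flat complete intersection over $\Z_3$, so it has a $\overline\Z_3$-point. Together with Lemma \ref{new}, this proves Theorem \ref{thm:main}(1).

The set of $g$ with a zero in $(3\Z_3)^c$ is closed. It contains the set of $g$ with a zero at which the Jacobian determinant is non-zero, and this set is open by Hensel's lemma. The difference of the two has measure zero. Indeed, fix the non-constant part of $g$. It maps a ball of radius $3^{-n}$ about a critical point to a set of measure $O(3^{-n(c+1)})$, so its critical values have measure zero. Almost every constant term therefore gives no singular zero. Using Lemma \ref{new} again, we obtain the convergence to $\kappa$ in Theorem \ref{thm:main}(2).

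It remains to estimate $\kappa$. The cases $c=0$, $c=1$ and $c\ge2$ have probabilities $\eta_\infty$, $\frac34\eta_\infty$ and $1-\frac74\eta_\infty$. A zero can exist only if $9\mid g(0)$, which has probability $3^{-c}$. If $c=1$ and $9\mid g(0)$, then $g(3u)/9\bmod3$ is a uniformly distributed polynomial in $u$ of degree at most two. Of these $27$ polynomials, $12$ have a simple root, $6$ have a double root, one is zero, and the rest have no root.

At a double root $u_0$, substitute $u=u_0+3u'$. With probability $1/3$ the result is again divisible by $9$, and otherwise there is no zero. After dividing by $9$, the reduction is a quadratic with unit leading coefficient and uniformly distributed lower coefficients. It has simple roots, a double root or no root with equal probability. The probability $x$ of a zero in the case of a double root therefore satisfies $x=(1+x)/9$, so $x=1/8$. Hence
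\[
0\le\kappa-\eta_\infty-\frac{\eta_\infty}4\cdot\frac{12+6/8}{27}\le\frac{\eta_\infty}{108}+\frac19\Big(1-\frac74\eta_\infty\Big),
\]
which gives $0.626<\kappa<0.634$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} A. Alsetri and X. Shao, \emph{Burgess-type character sum estimates over generalized arithmetic progressions of rank $2$}, arXiv:2509.07765.
\bibitem{Boston} N. Boston, appendix to B. Mazur and A. Wiles, \emph{On $p$-adic analytic families of Galois representations}, Compositio Math. \textbf{59} (1986).
\bibitem{Burgess} D. A. Burgess, \emph{On character sums and $L$-series}, Proc. London Math. Soc. (3) \textbf{12} (1962), 193--206.
\bibitem{FU} M. Fischer and P. V. Uttenthal, \emph{The spin of prime ideals and level-raising of even Galois representations}, arXiv:2512.14901.
\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{The polynomial $X^2+Y^4$ captures its primes}, Ann. of Math. \textbf{148} (1998), 945--1040.
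\bibitem{FIMR} J. Friedlander, H. Iwaniec, B. Mazur and K. Rubin, \emph{The spin of prime ideals}, Invent. Math. \textbf{193} (2013), 697--749.
\bibitem{Gerth} F. Gerth III, \emph{The $4$-class ranks of quadratic fields}, Invent. Math. \textbf{77} (1984), 489--515.
\bibitem{KR} C. Khare and R. Ramakrishna, \emph{Lifting torsion Galois representations}, Forum Math. Sigma \textbf{3} (2015), e14.
\bibitem{KM} P. Koymans and D. Milovic, \emph{On the $16$-rank of class groups of $\Q(\sqrt{-2p})$ for primes $p\equiv1\bmod4$}, Int. Math. Res. Not. (2019), 7406--7427.
\bibitem{Lang} S. Lang, \emph{Algebraic number theory}, 2nd ed., Springer, 1994.
\bibitem{LOS} R. J. Lemke Oliver and A. Smith, \emph{Faithful Artin induction and the Chebotarev density theorem}, arXiv:2405.08383.
\bibitem{Neukirch} J. Neukirch, \emph{Algebraic number theory}, Springer, 1999.
\bibitem{even1} R. Ramakrishna, \emph{Deforming an even representation}, Invent. Math. \textbf{132} (1998), 563--580.
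\bibitem{even2} R. Ramakrishna, \emph{Deforming an even representation II. Raising the level}, J. Number Theory \textbf{72} (1998), 92--109.
\bibitem{Ribet} K. Ribet, \emph{Congruence relations between modular forms}, Proceedings of the International Congress of Mathematicians (Warsaw, 1983), 503--514.
\bibitem{Smith} A. Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.
\bibitem{Utt} P. V. Uttenthal, \emph{Level-raising of even representations of tetrahedral type and equidistribution of lines in the projective plane}, arXiv:2310.14352.
\end{thebibliography}
\end{document}
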